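\documentclass[twoside,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A superexponential saving for off-diagonal Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ramsey number $R(\ell,k)$ is the smallest $n$ for which each graph on
$n$ vertices has a clique of order $\ell$ or an independent set of order
$k$. We show that, for an absolute constant $A$ and all integers
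$\ell\ge1$ and $k\ge16\ell$,
\[
 R(\ell+1,k+1)\le
 \left(\frac{A\log\log(k/\ell)}{\log(k/\ell)}\right)^{\ell-1}
 \binom{k+\ell}{\ell}.
\]
Up to the double logarithm, this extends the Ajtai--Koml\'os--Szemer\'edi
bound from fixed $\ell$ to all $\ell\le k/16$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

For positive integers $\ell$ and $k$, write $R(\ell,k)$ for the smallest
$n$ such that each graph on $n$ vertices has a clique of order $\ell$ or
an independent set of order $k$. Erd\H{o}s and Szekeres \cite{ES} showed
that
\begin{equation}\label{eq:ES}
 R(\ell+1,k+1)\le\binom{k+\ell}{\ell}.
\end{equation}
Graphs in this paper are finite and simple, and $\log$ is the natural
logarithm. The clique number and independence number of $G$ are
$\omega(G)$ and $\alpha(G)$. A constant is called absolute if it depends
on none of the parameters.

For fixed $\ell\ge2$, Ajtai, Koml\'os, and Szemer\'edi \cite{AKS} proved
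that there is a constant $B_\ell$ with
\begin{equation}\label{eq:AKS}
 R(\ell+1,k+1)\le\frac{B_\ell\,k^\ell}{(\log k)^{\ell-1}}
 \qquad(k\ge2).
\end{equation}
Li, Rousseau, and Zang \cite{LRZ} replaced $B_\ell$ by $1+o(1)$ as
$k\to\infty$. These bounds save a logarithm for each vertex of the
forbidden clique after the second. They lack the factor $1/\ell!$ in
\eqref{eq:ES}, however, and their right-hand sides exceed that of
\eqref{eq:ES} once $\ell$ is a large multiple of $\log k$.

When $\ell$ is comparable to $k$, subexponential improvements of
\eqref{eq:ES} are due to Thomason, Conlon, and Sah
\cite{Thomason,Conlon,Sah}. The book algorithm of Campos, Griffiths,
Morris, and Sahasrabudhe \cite{CGMS} saves a factor $e^{-\ell/400+o(k)}$.
Gupta, Ndiaye, Norin, and Wei \cite{GNNW} obtained
\[
 R(\ell,k)\le e^{g(\ell/k)k+o(k)}\binom{k+\ell}{\ell},
 \qquad g(x)=(-0.25x+0.03x^2+0.08x^3)e^{-x},
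\]
for $\ell\le k$, and a saving of $e^{-0.21\ell+O(\log k)}$ for
$\ell=o(k)$. Later work on the diagonal case includes \cite{LW,CFW}.
Balister et al.\ \cite{BalisterEtAl} and Yang and Mao \cite{YM} treat
more colors, and \cite{Morris} is a survey. In the opposite direction,
Brada\v{c} \cite{Bradac} showed that $R(\ell+1,k)=k^{\ell+o(1)}$ for
fixed $\ell$, and that $R(\ell,k)=(k/\ell)^{(1+o(1))\ell}$ when $\ell$
and $k/\ell$ both tend to infinity.

To our knowledge, every earlier bound for $\ell\gg\log k$ improves
\eqref{eq:ES} by at most $K^{-\ell}$, where $K$ stays bounded however
large $k/\ell$ is. This left open whether the saving in \eqref{eq:AKS}
has an analogue for growing cliques, and even whether $K$ can be taken to
tend to infinity with $k/\ell$. Our main result answers both questions.

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ such that, for all integers $\ell\ge1$
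and $k\ge16\ell$,
\[
 R(\ell+1,k+1)\le
 \left(\frac{A\log\log(k/\ell)}{\log(k/\ell)}\right)^{\ell-1}
 \binom{k+\ell}{\ell}.
\]
\end{theorem}

We deduce it from a bound on the independence number of a graph in which
small cliques have few common neighbors.

\begin{theorem}\label{thm:independence}
There is an absolute constant $q_0>0$ with the following property. Let
$0<q\le q_0$, and let $G$ have $n=q^{-h}$ vertices, where $h\ge1000$ is
real. Suppose that $\omega(G)\le2h$ and that each clique $Q$ with
$|Q|\le h/10$ has at most $q^{|Q|}n$ common neighbors. Then
\[
 \alpha(G)>\frac{\log n}{400\,q\log\log(1/q)}.
\]
\end{theorem}

\begin{corollary}\label{cor:ratio}
For every $K\ge1$ there is $C_K$ such that
$R(\ell+1,k+1)\le K^{-\ell}\binom{k+\ell}{\ell}$ whenever $\ell\ge2$ and
$k\ge C_K\ell$. Moreover, for every real $C\ge16$,
\[
 \limsup_{\ell\to\infty}R(\ell,\lceil C\ell\rceil)^{1/\ell}
 \le\frac{4AC\log\log C}{\log C}.
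\]
\end{corollary}

The earlier upper bounds for the limit superior in
Corollary~\ref{cor:ratio} are linear in $C$. By Brada\v{c}'s result, the
denominator $\log C$ cannot be replaced by a positive power of $C$.
Theorem~\ref{thm:independence} is sharp apart from a factor
$O(\log\log(1/q))$. Indeed, for fixed $q$ and $n\to\infty$, the random
graph $G(n,q/2)$ satisfies its hypotheses and has independence number at
most $5q^{-1}\log n$, with high probability.

We have not been able to remove the double logarithm from either theorem.
For bounded $\ell$, the bound \eqref{eq:AKS} is therefore stronger than
Theorem~\ref{thm:main}, and we use it to start the induction. The
constant $A$ is large, so nothing new is obtained near the diagonal.

One feature of the argument of Yang and Mao \cite{YM}, which builds on
\cite{CGMS,BalisterEtAl}, is the starting point of the proof. This
is their use of short books. A short spine can be found in a set much
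smaller than the page. If the whole page is retained, then any excess
over the Erd\H{o}s--Szekeres ratio is a gain that can be repeated. In a
minimal counterexample, all short books therefore have small pages, which
is the hypothesis of Theorem~\ref{thm:independence}. Like them, we also
apply an entire function with nonnegative Taylor coefficients to a Gram
kernel of neighborhoods. We need no roots-of-unity filter, and we find
our books by dependent random choice \cite{FS}.

The new step is to take the neighborhoods inside a maximum independent
set $I$. Put $L=\log(1/q)$ and $\kappa(x,y)=|N(x)\cap N(y)\cap I|$. The
kernel $L^{\kappa(x,y)}$ is a positive combination of rank-one kernels in
two ways. In the first, each term is supported on the vertices whose
neighbors in $I$ all lie in a random subset of density $1/L$. If $I$ is
too small, the exchange argument of Erd\H{o}s and Szemer\'edi \cite{ESz}
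makes these terms dense. In the second, each term is the common
neighborhood of a subset of $I$. The terms that matter here are on large
vertex sets, where excess density would produce a forbidden book. The two
combinations have the same edge density, and this is the contradiction.

Section~\ref{sec:prelim} fixes the parameters and records two elementary
estimates. The first expansion is analyzed in
Section~\ref{sec:correlation}, and the required books are constructed in
Section~\ref{sec:books}. In Section~\ref{sec:proofs} we bound the second
expansion and finish the proofs.

\section{Preliminaries}\label{sec:prelim}

For a vertex set $J$ in a graph $G$, let $N_G(J)$ be the set of vertices
adjacent to every member of $J$. Thus $N_G(\varnothing)=V(G)$. We write
$N_G(v)$ for $N_G(\{v\})$ and omit the subscript when the graph is clear.
A \emph{book} consists of a clique $Q$, its \emph{spine}, and a subset of
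$N(Q)$, its \emph{page}. We write $x\sim y$ for adjacency, and
\[
 \cE(Y)=|\{(x,y)\in Y\times Y:x\sim y\}|.
\]
Sums over $x\sim y$ also run over ordered pairs.

We use the following forms of Chernoff's inequality. If $X$ is binomial
with mean at most $\mu$, then
\begin{equation}\label{eq:chernoff}
 \Pp(X\ge3\mu/2)\le e^{-\mu/10},\qquad \Pp(X\ge2\mu)\le e^{-\mu/3}.
\end{equation}
If the mean equals $\mu$, then $\Pp(X\le3\mu/4)\le e^{-\mu/32}$. For an
integer $u\ge1$ and a real $a\ge u$, we also use
\begin{equation}\label{eq:subsets}
 \sum_{i=0}^u\frac{a^i}{i!}
 \le\left(\frac au\right)^u\sum_{i=0}^u\frac{u^i}{i!}
 \le\left(\frac{ea}u\right)^u.
\end{equation}
In particular, a set of size at most $a$ has at most $(ea/u)^u$ subsets
of size at most $u$.

Until the end of the proof of Theorem~\ref{thm:independence}, fix
$0<q\le q_0$ and $h\ge1000$ such that $q^{-h}$ is an integer, and put
\[
 n=q^{-h},\qquad L=\log(1/q),\qquad T=\frac{\log n}{400\log L}.
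\]
The absolute constant $q_0$ is taken small enough for the numerical
inequalities below, all of which are uniform in $h$. In particular, both
$L$ and $n$ exceed any prescribed absolute constant, and
\begin{equation}\label{eq:parameters}
 h\le T\le hL=\log n,\qquad q^{-1}\le n^{1/1000},\qquad
 L^{4T}=n^{1/100}.
\end{equation}
Call a graph $F$, of any order, \emph{admissible} if
\[
 \omega(F)\le2h\qquad\text{and}\qquad\alpha(F)\le T/q.
\]
Induced subgraphs of admissible graphs are admissible.

\begin{lemma}\label{lem:ramsey}
For every integer $t\ge h/L^2$ there is an integer $R_t$ with
$t\le R_t\le q^{-2t}/2$ such that every set of $R_t$ vertices in an
admissible graph contains a clique of order $t$.
\end{lemma}

\begin{proof}
Let $a=\lfloor hL/q\rfloor$ and $R_t=\binom{a+t}{t}\ge t$. Admissible
graphs have independence number at most $a$, so \eqref{eq:ES} supplies
the clique. Since $a/t\le L^3/q$,
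\[
 R_t\le\bigl(e(1+L^3/q)\bigr)^t\le(q^{-2}/2)^t\le q^{-2t}/2.\qedhere
\]
\end{proof}

The next lemma is a weighted form of the argument of Erd\H{o}s and
Szemer\'edi \cite{ESz}.

\begin{lemma}\label{lem:exchange}
Let $F$ be an admissible graph with $\alpha(F)\le b$, where
$0<b\le hL/q$. Let $\nu$ be a probability measure on $V(F)$ such that
$\nu(x)\le n^{-1/6}$ for every vertex $x$. Then
\[
 \sum_{x\sim y}\nu(x)\nu(y)\ge\frac{h}{200b}.
\]
\end{lemma}

\begin{proof}
Put $d=h/(200b)$ and suppose that the sum is less than $d$. By Markov's
inequality, the set $F_1=\{x:\nu(N(x))\le2d\}$ has $\nu(F_1)\ge1/2$. Let
$I$ be a largest independent subset of $F_1$. Then
\[
 \sum_x\nu(x)|N(x)\cap I|=\sum_{v\in I}\nu(N(v))\le2db=\frac h{100}.
\]
The vertices with more than $h/25$ neighbors in $I$ therefore have
measure at most $1/4$. Also $\nu(I)\le bn^{-1/6}\le1/8$ by
\eqref{eq:parameters}. Let $u=\lfloor h/25\rfloor\ge h/50$, and let $F_2$
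consist of the vertices of $F_1\setminus I$ with at most $u$ neighbors in
$I$. We have $\nu(F_2)\ge1/8$, and hence
\begin{equation}\label{eq:F2}
 |F_2|\ge n^{1/6}/8.
\end{equation}

Partition $F_2$ according to the set $N(x)\cap I$. By \eqref{eq:subsets},
the number of classes is at most
\[
 \left(\frac{ehL}{qu}\right)^u\le\left(\frac{50eL}{q}\right)^u
 \le q^{-2u}\le n^{2/25}.
\]
Consider the class on which $N(x)\cap I=S$. If $I'$ is an independent
subset of this class, then $(I\setminus S)\cup I'$ is an independent
subset of $F_1$. Thus $|I'|\le|S|\le u$. The class has clique number at
most $2h$, so by \eqref{eq:ES} it has at most $2^{2h+u}\le8^h$ vertices.
It follows that
\[
 |F_2|\le n^{2/25}8^h=n^{2/25+(\log8)/L},
\]
contrary to \eqref{eq:F2}.
\end{proof}

\section{A correlation inequality}\label{sec:correlation}

Let $I$ and $U$ be disjoint vertex sets in a graph $H$. For $x,y\in U$
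and $J\subseteq I$, define
\[
 \sigma(x)=N_H(x)\cap I,\qquad
 \kappa(x,y)=|\sigma(x)\cap\sigma(y)|,\qquad
 U_J=U\cap N_H(J).
\]
Thus $\kappa$ is the Gram kernel of the indicator vectors of the sets
$\sigma(x)$, and $x\in U_J$ exactly when $J\subseteq\sigma(x)$. Set
\begin{equation}\label{eq:Z}
 Z=\sum_{J\subseteq I}(L-1)^{|J|}|U_J|^2,\qquad
 Z'=\sum_{J\subseteq I}(L-1)^{|J|}\cE(U_J).
\end{equation}
The term $J=\varnothing$ shows that $Z\ge|U|^2$.

Let $S$ be a random subset of $I$ containing each vertex independently
with probability $1/L$. For $x\in U$, put
\[
 f_S(x)=
 \begin{cases}
  L^{|\sigma(x)|},&\sigma(x)\subseteq S,\\
  0,&\text{otherwise},
 \end{cases}
 \qquad\text{and let}\qquad M_S=\sum_{x\in U}f_S(x).
\]

\begin{lemma}\label{lem:identity}
With this notation,
\[
 Z=\E M_S^2,\qquad
 Z'=\E\sum_{\substack{x,y\in U\\x\sim y}}f_S(x)f_S(y).
\]
\end{lemma}

\begin{proof}
For all $x,y\in U$,
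\[
 \E\bigl(f_S(x)f_S(y)\bigr)
 =L^{|\sigma(x)|+|\sigma(y)|-|\sigma(x)\cup\sigma(y)|}
 =L^{\kappa(x,y)}
 =\sum_{J\subseteq\sigma(x)\cap\sigma(y)}(L-1)^{|J|}.
\]
The last sum runs over those $J$ for which $x,y\in U_J$. Summing over all
pairs gives the first identity, and summing over adjacent pairs gives the
second.
\end{proof}

\begin{theorem}\label{thm:correlation}
Let $H$ be admissible and let $I$ be a maximum independent set of $H$.
Suppose that $U\subseteq V(H)\setminus I$ satisfies $|U|\ge n^{1/5}/4$
and that $|\sigma(x)|\le4T$ for every $x\in U$. Then
\[
 Z'\ge\tfrac12(q\log L)\,Z.
\]
\end{theorem}

\begin{proof}
Put
\[
 b=\frac{2T}{qL}=\frac{h}{200\,q\log L}.
\]
Say that $S$ is \emph{good} if $|S|\le b$ and $M_S\ge|U|/2$. The outcomes
with $M_S<|U|/2$ contribute at most $|U|^2/4$ to $\E M_S^2$. Next,
$\E|S|=|I|/L\le b/2$, and we always have $M_S\le L^{4T}|U|$. By
\eqref{eq:chernoff}, the outcomes with $|S|>b$ contribute at most
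\[
 L^{8T}\exp\!\left(-\frac{T}{3qL}\right)|U|^2\le\frac{|U|^2}4,
\]
since $T\ge1$ and $1/(3qL)\ge8\log L+2$. As $Z\ge|U|^2$,
Lemma~\ref{lem:identity} yields
\begin{equation}\label{eq:good}
 \E\bigl(M_S^2\1_{\{S\text{ good}\}}\bigr)\ge Z/2.
\end{equation}

Fix a good $S$, and let $F$ be the subgraph of $H$ induced by
$\{x\in U:\sigma(x)\subseteq S\}$. It is disjoint from $I$ and sends no
edge to $I\setminus S$. Any independent set of $F$ can therefore replace
$S$ in $I$. Since $I$ is maximum, $\alpha(F)\le|S|\le b$. The function
$\nu=f_S/M_S$ is a probability measure on $V(F)$, and
\eqref{eq:parameters} gives
\[
 \nu(x)\le\frac{2L^{4T}}{|U|}\le8n^{1/100-1/5}\le n^{-1/6}.
\]
Lemma~\ref{lem:exchange} now shows that
\[
 \sum_{x\sim y}f_S(x)f_S(y)\ge\frac{h}{200b}M_S^2=(q\log L)M_S^2.
\]
Take expectations, discard the outcomes that are not good, and apply
\eqref{eq:good} and Lemma~\ref{lem:identity}.
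\end{proof}

\section{Short books}\label{sec:books}

Our book lemma combines dependent random choice \cite{FS} with
Erd\H{o}s's double count of cliques \cite{Erdos}. The set $X$ that
supplies the spine may be far smaller than the set $Y$ that supplies the
page, and the two sets may overlap.

\begin{lemma}\label{lem:book}
Let $X$ and $Y\ne\varnothing$ be vertex sets in an admissible graph, and
let $\beta>0$. Suppose that every vertex of $X$ has at least $\beta|Y|$
neighbors in $Y$. Let $t\ge h/L^2$ and $j\ge1$ be integers such that
$\beta^j|X|\ge q^{-2t}$. Then there is a clique $Q\subseteq X$ of order
$t$ with
\[
 |N(Q)\cap Y|\ge\bigl(\beta q^{2t/j}\bigr)^t|Y|.
\]
\end{lemma}

\begin{proof}
Let $R=R_t$ be given by Lemma~\ref{lem:ramsey}. If $|W|\ge R$, then
counting pairs consisting of an $R$-subset of $W$ and a $t$-clique inside
it shows that $W$ contains at least
$\binom{|W|}t/\binom Rt\ge(|W|/R)^t$ cliques of order $t$. Hence every
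vertex set $W$ contains at least $(|W|/R)^t-1$ such cliques.

Choose $y_1,\ldots,y_j$ independently and uniformly from $Y$, and let
$W=X\cap N(\{y_1,\ldots,y_j\})$. Then $\E|W|\ge\beta^j|X|$. Put
$z=\beta^j|X|/R$, so that $z\ge2$. By convexity, the expected number of
$t$-cliques in $W$ is at least
\[
 z^t-1\ge(z/2)^t\ge\bigl(\beta^jq^{2t}|X|\bigr)^t.
\]
This expectation equals $\sum_Q(|N(Q)\cap Y|/|Y|)^j$, where $Q$ ranges
over the $t$-cliques in $X$. The sum has at most $|X|^t$ terms, so one of
them is at least $(\beta^jq^{2t})^t$. Taking $j$th roots proves the
lemma.
\end{proof}

For the remainder of this section, suppose that $G$ is a counterexample
to Theorem~\ref{thm:independence}. Thus $G$ is admissible, has $n$
vertices, and satisfies
\begin{equation}\label{eq:thin}
 |N_G(Q)|\le q^{|Q|}n\qquad
 \text{for every clique }Q\text{ with }|Q|\le h/10.
\end{equation}

\begin{lemma}\label{lem:heavy}
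If $Y\subseteq V(G)$ and $|Y|>n^{49/50}$, then fewer than $\sqrt n$
vertices of $G$ have at least $q^{1/2}|Y|$ neighbors in $Y$.
\end{lemma}

\begin{proof}
Let $X$ be the set of these vertices, and suppose that $|X|\ge\sqrt n$.
Take $t=\lfloor h/12\rfloor$, $j=8t$, and $\beta=q^{1/2}$. Then
$\beta^j|X|\ge q^{4t-h/2}\ge q^{-2t}$. Lemma~\ref{lem:book} gives a
$t$-clique with at least $q^{3t/4}|Y|$ common neighbors. By
\eqref{eq:thin} and $t/4\ge h/50$,
\[
 |Y|\le q^{t/4}n\le q^{h/50}n=n^{49/50},
\]
a contradiction.
\end{proof}

Condition \eqref{eq:thin} concerns only cliques, whereas the sets $J$ in
\eqref{eq:Z} are independent. By passing to a random subgraph, we obtain
a weaker bound that holds for all vertex sets.

\begin{lemma}\label{lem:sample}
There is an induced subgraph $H$ of $G$ on $m\ge\frac34n^{1/5}$ vertices
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
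\item Every clique $Q$ of $H$ with $|Q|\le h/10$ satisfies
$|N_H(Q)|\le2q^{|Q|}m$.
\item Every $J\subseteq V(H)$ satisfies
$|N_H(J)|\le2\max\{q^{|J|/4},n^{-1/50}\}\,m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sequence $(v_1,\ldots,v_j)$ of distinct vertices of $G$, write
$Y_i=N_G(\{v_1,\ldots,v_i\})$, with $Y_0=V(G)$. Call position $i$
\emph{heavy} if
\[
 |Y_{i-1}|>n^{49/50}\qquad\text{and}\qquad|Y_i|\ge q^{1/2}|Y_{i-1}|.
\]
Call the sequence \emph{bad} if $j\ge1$ and at least $j/2$ positions are
heavy. Given $v_1,\ldots,v_{i-1}$, Lemma~\ref{lem:heavy} leaves fewer
than $\sqrt n$ choices of $v_i$ that make position $i$ heavy. So there
are at most $2^jn^{3j/4}$ bad sequences of length $j$. If a sequence is
not bad, then
\begin{equation}\label{eq:not-bad}
 |Y_j|\le\max\{q^{j/4},n^{-1/50}\}\,n.
\end{equation}
Indeed, if $|Y_j|>n^{49/50}$, then the same holds for all earlier $Y_i$,
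and each position that is not heavy shrinks the current set by a factor
of at least $q^{-1/2}$.

Form $V'$ by keeping each vertex independently with probability
$p=n^{-4/5}$. The expected number of bad sequences contained in $V'$ is
at most
\[
 \sum_{j\ge1}\bigl(2n^{-1/20}\bigr)^j<\frac14.
\]
With probability at least $3/4$, the size $m=|V'|$ is at least
$\frac34n^{1/5}$. For a fixed $J\subseteq V(G)$, the inequality
\begin{equation}\label{eq:transfer}
 |N_G(J)\cap V'|\le\tfrac32p\max\{|N_G(J)|,n^{9/10}\}
\end{equation}
fails with probability at most $\exp(-n^{1/10}/10)$, by
\eqref{eq:chernoff}. There are at most $(n+1)^h$ sets $J$ with
$|J|\le h$, and $h\le\log n$. Hence \eqref{eq:transfer} holds for all of
them with probability at least $3/4$.

Choose $V'$ of size $m\ge\frac34n^{1/5}$ that contains no bad sequence
and satisfies \eqref{eq:transfer} whenever $|J|\le h$. Let $H=G[V']$, and
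note that $\frac32pn\le2m$. Part~(i) follows from \eqref{eq:thin} and
\eqref{eq:transfer}, since $q^{|Q|}n\ge n^{9/10}$. For $|J|\le h$,
part~(ii) follows from \eqref{eq:not-bad} and \eqref{eq:transfer}. For a
larger $J$, apply this to a subset of size $\lfloor h\rfloor$ and use
$q^{\lfloor h\rfloor/4}\le n^{-1/50}$.
\end{proof}

Fix $H$ and $m$ as in Lemma~\ref{lem:sample}. A second application of the
book lemma, with a shorter spine, controls the density of large subsets
of $H$ up to a constant factor.

\begin{lemma}\label{lem:density}
Suppose that $h>L^4$, and put $s=h/L^2$. Every $Y\subseteq V(H)$ with
$|Y|\ge e^{-s}m$ satisfies $\cE(Y)\le9q|Y|^2$.
\end{lemma}

\begin{proof}
Let $X$ be the set of vertices in $Y$ with at least $8q|Y|$ neighbors in
$Y$. We claim that $|X|<n^{8/L}$. Suppose otherwise, and put
$t=\lceil s\rceil$ and $j=\lceil2Lt\rceil$. Then $L^2\le t\le2s\le h/10$
and
\[
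 j+2t\le4Lt\le8h/L.
\]
Consequently $(8q)^j|X|\ge q^{j-8h/L}\ge q^{-2t}$. Also
$q^{2t/j}\ge q^{1/L}=1/e$. Lemma~\ref{lem:book}, applied in $H$, gives a
$t$-clique $Q$ with
\[
 |N_H(Q)|\ge(8q/e)^te^{-s}m\ge(8/e^2)^tq^tm>2q^tm.
\]
This contradicts Lemma~\ref{lem:sample}(i) and proves the claim.

Since $e^{-s}=n^{-1/L^3}$, it follows from \eqref{eq:parameters} that
$q|Y|\ge\frac34n^{1/5-1/1000-1/L^3}\ge n^{8/L}$. Therefore
\[
 \cE(Y)\le8q|Y|^2+|X||Y|\le9q|Y|^2.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We keep the counterexample $G$ and its subgraph $H$ from
Section~\ref{sec:books}. Let $I$ be a maximum independent set of $H$, and
set
\[
 U=\{x\in V(H)\setminus I:|N_H(x)\cap I|\le4T\}.
\]
By Lemma~\ref{lem:sample}(i), all degrees in $H$ are at most $2qm$. Since
$|I|\le T/q$, at most $2Tm$ edges meet $I$. So at most $m/2$ vertices
have more than $4T$ neighbors in $I$. Moreover, $|I|\le m/6$ by
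\eqref{eq:parameters}. Thus
\begin{equation}\label{eq:U}
 |U|\ge m/3\ge n^{1/5}/4.
\end{equation}
Define $\sigma$, $\kappa$, $U_J$, $Z$, and $Z'$ as in
Section~\ref{sec:correlation}. Counting incidences and using
\eqref{eq:parameters}, we have
\begin{equation}\label{eq:first-moment}
 \sum_{|J|=j}|U_J|\le\frac{(4T)^j}{j!}|U|,\qquad
 \sum_{J}(L-1)^{|J|}|U_J|=\sum_{x\in U}L^{|\sigma(x)|}
 \le n^{1/100}|U|.
\end{equation}
Here and below, $J$ ranges over subsets of $I$. Put
\[
 j_0=\max\{16,\lceil Tq^{1/10}\rceil\}.
\]

\begin{lemma}\label{lem:tail}
We have
\[
 \sum_{|J|>j_0}(L-1)^{|J|}|U_J|^2\le q|U|^2.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:sample}(ii) and \eqref{eq:U} give
$|U_J|\le6(q^{|J|/4}+n^{-1/50})|U|$. Use this for one factor of
$|U_J|^2$, and use \eqref{eq:first-moment} for the other. The sum in the
lemma is then at most
\[
 6|U|^2\left(\sum_{j>j_0}\left(\frac{4eTLq^{1/4}}j\right)^j
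 +n^{-1/100}\right).
\]
For $j>j_0$, we have $T/j\le q^{-1/10}$, and so
$4eTLq^{1/4}/j\le4eLq^{3/20}\le q^{1/8}$. The inner sum is at most
$\sum_{j\ge17}q^{j/8}\le q^2$. Also $n^{-1/100}=q^{h/100}\le q^2$. The
total is at most $12q^2|U|^2\le q|U|^2$.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $Z'\le11qZ$.
\end{lemma}

\begin{proof}
Since $\cE(U_J)\le|U_J|^2$ and $Z\ge|U|^2$, Lemma~\ref{lem:tail} shows
that the sets with $|J|>j_0$ contribute at most $qZ$ to $Z'$. It remains
to bound the contribution of the other sets by $10qZ$.

Suppose first that $h\le L^4$. Then $T\le L^5$ and $j_0=16$. The empty
set contributes
\[
 \cE(U)\le2qm|U|\le6q|U|^2.
\]
A pair $x,y\in U$ lies in $U_J$ for at most
$\kappa(x,y)^{16}\le(4T)^{15}\kappa(x,y)$ nonempty sets $J$ of size at
most $16$. Lemma~\ref{lem:sample}(i), for cliques of orders one and two,
gives
\[
 \sum_{\substack{x,y\in U\\x\sim y}}\kappa(x,y)
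 \le\sum_{v\in I}\cE(N_H(v))
 \le\frac Tq\cdot2qm\cdot2q^2m=4Tq^2m^2.
\]
Hence the sets with $1\le|J|\le16$ contribute at most
\[
 (4TL)^{16}q^2m^2\le9(4L^6)^{16}q^2|U|^2\le q|U|^2.
\]
The total for $|J|\le j_0$ is at most $7qZ$.

Now suppose that $h>L^4$, and let $s=h/L^2$. By
Lemma~\ref{lem:density}, the sets $J$ with $|U_J|\ge e^{-s}m$ contribute
at most $9qZ$. Note that $j_0\le4T$. By \eqref{eq:first-moment},
\eqref{eq:subsets}, and \eqref{eq:U}, the remaining sets with
$|J|\le j_0$ contribute at most
\[
 e^{-s}m\,L^{j_0}\sum_{|J|\le j_0}|U_J|
 \le3e^{-s}\left(\frac{4eTL}{j_0}\right)^{j_0}|U|^2
 \le3e^{-s}q^{-j_0}|U|^2.
\]
The last step uses $T/j_0\le q^{-1/10}$. Since $T\le hL$ and $s>L^2$,
\[
 Lj_0\le17L+hL^2q^{1/10}=17L+sL^4q^{1/10}\le17L+s/2\le s-2L.
\]
Thus $3e^{-s}q^{-j_0}\le3q^2\le q$, and the total for $|J|\le j_0$ is at
most $10qZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
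Suppose that a counterexample $G$ exists, and construct $H$, $I$, and $U$
as above. By \eqref{eq:U}, they satisfy the hypotheses of
Theorem~\ref{thm:correlation}. That theorem and Lemma~\ref{lem:upper}
give
\[
 \tfrac12(q\log L)\,Z\le Z'\le11qZ.
\]
As $Z>0$, this forces $\log L\le22$, which is false when $q_0$ is small
enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With $B_\ell$ as in \eqref{eq:AKS}, choose
\[
 A\ge\max\Bigl\{800,\ 2\log(1/q_0),\
 \max_{2\le\ell\le1000}\ell!\,B_\ell\Bigr\}.
\]
For $x\ge16$, write $\eps(x)=A\log\log x/\log x$. Since $\log16>e$, this
function is decreasing and satisfies $\eps(x)\ge A/\log x$.

Fix $k$ and use induction on $\ell\le k/16$. The case $\ell=1$ is
\eqref{eq:ES}. For $2\le\ell\le1000$, the result follows from
\eqref{eq:AKS}, because
\[
 \eps(k/\ell)^{\ell-1}\binom{k+\ell}\ell
 \ge\frac{A^{\ell-1}k^\ell}{\ell!\,(\log k)^{\ell-1}}.
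\]
Let $\ell>1000$, and put $\eps=\eps(k/\ell)$ and $\lambda=\log(k/\ell)$.
By \eqref{eq:ES}, we may assume that $\eps<1$. Then $\lambda>A$. Set
\[
 q=\frac{\ell}{\eps k},\qquad L=\log(1/q)=\lambda+\log\eps.
\]
Since $1/\lambda\le\eps<1$, we have $\lambda/2\le L\le\lambda$. In
particular, $q\le e^{-A/2}\le q_0$.

For $1\le i\le\ell$, define $\Phi_i=\eps^{i-1}\binom{k+i}i$. The
induction hypothesis and the monotonicity of $\eps(x)$ give
$R(i+1,k+1)\le\Phi_i$ for $i<\ell$. For $2\le i\le\ell$,
\begin{equation}\label{eq:ratio}
 \frac{\Phi_{i-1}}{\Phi_i}=\frac{i}{\eps(k+i)}\le q.
\end{equation}
Suppose that $R(\ell+1,k+1)>\Phi_\ell$. Then there is a graph $G$ on
$n>\Phi_\ell-1$ vertices with $\omega(G)\le\ell$ and $\alpha(G)\le k$.
Since $\binom{k+\ell}\ell\ge k^\ell/\ell!\ge2(k/\ell)^\ell$ and $\eps<1$,
we have $\Phi_\ell\ge2q^{-\ell}$. Hence $n=q^{-h}$ for some $h\ge\ell$.
In particular, $h\ge1000$ and $\omega(G)\le2h$.

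Let $Q$ be a clique of order $t\ge1$. If $t=\ell$, then $N(Q)$ is empty.
If $t<\ell$, then $N(Q)$ induces a graph with clique number at most
$\ell-t$ and independence number at most $k$. By \eqref{eq:ratio},
\[
 |N(Q)|\le\Phi_{\ell-t}-1\le q^t\Phi_\ell-1\le q^t(\Phi_\ell-1)<q^tn.
\]
Theorem~\ref{thm:independence} therefore applies to $G$, and it gives
\[
 \alpha(G)>\frac{\ell L}{400\,q\log L}
 =\frac{\eps kL}{400\log L}
 \ge\frac{\eps k\lambda}{800\log\lambda}
 =\frac{Ak}{800}\ge k.
\]
This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
Choose $C_K\ge16$ with $\eps(C_K)\le K^{-2}$. The first assertion follows
from Theorem~\ref{thm:main}, since $2(\ell-1)\ge\ell$ for $\ell\ge2$. For
the second, let $k=\lceil C\ell\rceil$. Then $\eps(k/\ell)\le\eps(C)$ and
$\binom{k+\ell}\ell\le(e(C+2))^\ell\le(4C)^\ell$. Thus
\[
 R(\ell,k)\le R(\ell+1,k+1)\le\eps(C)^{\ell-1}(4C)^\ell.
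\]
Take $\ell$th roots and let $\ell\to\infty$.
\end{proof}

\end{document}
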